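\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\BPn}{BP\langle n\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\colim}{colim}

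\begin{document}
\title[Projective dimension of bordism]{Gorenstein duality and the projective dimension of the bordism of classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Complex bordism, classifying space, projective dimension, Gorenstein duality, Cousin complex}
\thanks{2020 {\it Mathematics Subject Classification}: 55N22, 55N91, 55R35, 13D45, 18G20.}

\begin{abstract}
We use Gorenstein duality to show that the complex bordism of the classifying space of a compact Lie group has finite projective dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We prove a finiteness theorem for the complex bordism of classifying spaces and of Borel constructions. If $G$ is a compact Lie group, for instance a finite group, and $X$ is a finite $G$-CW complex, then
$$\mathrm{proj.dim}_{MU_*}\,MU_*(EG\times_GX)<\infty$$
(Theorem \ref{thm:main}). In particular $MU_*(BG)$ has a free resolution of finite length. We will see that the same follows for arithmetic groups and mapping class groups, and that $BP_*(BG)$ determines $\BPn_*(BG)$ by a tensor product for all large $n$.

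For finite complexes, the finiteness is due to Conner and Smith \cite{CS}. For infinite complexes it can fail, as Johnson and Wilson showed for $K(\Z/p,2)$ \cite{JW77}. Landweber proved that for a finite group the dimension is at most one exactly when the group has periodic cohomology \cite{La71}, and Johnson and Wilson computed it for elementary abelian groups \cite{JW85}. The conjectural relation between the dimension and the rank of $G$, which goes back to Landweber, would in particular make the dimension finite. We know of no earlier proof of finiteness, even for all finite abelian groups. Our argument makes no assertion about the value of the dimension.

The difficulty is that modules of finite projective dimension are not closed under kernels and cokernels, so that one cannot simply induct on equivariant cells. We reduce to a torus and place the Borel homology at the end of a finite complex, the Cousin complex of the filtration by the rank of isotropy groups. We then show that Cousin complexes with coherent homology \emph{are} closed under kernels and cokernels.

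This last step is where duality enters. Davis and Greenlees \cite{DG} compare the homology and cohomology of torsion spaces using the fact that, over a Gorenstein ring, the dual of a torsion module lies in a single degree. The bordism of $BG$ is not torsion in their sense. We apply the same piece of algebra at each invariant prime of the equivariant Lazard ring, and use the resulting dual complexes to truncate arbitrary coherent complexes.

Several other ideas are borrowed. The topological complex is a version of the Atiyah--Bredon complex \cite{Br}, and the passage to Borel homology is the local cohomology theorem of \cite{GM}. The truncation is modelled on the perverse coherent $t$-structures of Deligne, Arinkin--Bezrukavnikov and Kashiwara \cite{AB,Kas}. Those results concern Noetherian schemes and do not apply here, so we give a complete proof. The codimension estimate it needs comes from a theorem of Hausmann and Meier \cite{HM}.

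\section{Equivariant Lazard rings}
\label{sec:Lazard}
In this section we recall some facts about equivariant bordism for a torus, and establish the coherence properties that we will need.

\subsection{Notation and known facts}
Until Theorem \ref{thm:main}, everything is localized at a prime $p$. Modules are graded, elements and ideals are homogeneous, and shifts of this internal grading are suppressed. Complexes are indexed homologically unless we speak of their cohomology. A module is \emph{perfect} if it has a finite resolution by finitely generated projectives. If two terms of a short exact sequence are perfect then so is the third.

Let $L=MU_*$ and $I_m=(p,v_1,\ldots,v_{m-1})$, with $I_0=0$. The ring $L$ is coherent, and finitely presented $L$-modules are perfect. By Landweber's filtration theorem \cite{La73}, a finitely presented $MU_*MU$-comodule has a finite filtration with quotients of the form $L/I_m$. In particular the radical of a proper finitely generated invariant ideal is some $I_m$.

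Let $T$ be a torus of dimension $r$. Subgroups are closed, so they satisfy the descending chain condition. We write $A[p]$ for the subgroup of $A$ killed by $p$, and
$$\rk A=\dim_{\Fp}A[p]=\dim A+\rk\pi_0A .$$
Let $MU_A$ be homotopical equivariant bordism, and put $R_A=\pi_*^AMU_A$ and $R=R_T$. The theory $MU^T_*(\cdot)=\pi_*^T(MU_T\wedge\cdot)$ takes values in comodules over the Hopf algebroid $(R,\Psi)$, where $\Psi=MU^T_*(MU_T)$. An unqualified \emph{comodule} is a $\Psi$-comodule. We use the following standard facts.

\begin{enumerate}
\item The ring $R_A$ is in even degrees and is free over $L$ \cite{Com}.
\item For a complex representation $V$, the comodule $\cL_V=MU^T_*(S^V)$ is free of rank one, and $S^0\to S^V$ induces multiplication by the Euler class $e_V$. A \emph{twist} of $M$ is a shift of $\cL_V\otimes\cL_W^{-1}\otimes M$.
\item Schubert cells express $MU_T$ as a filtered colimit of finite $T$-spectra built from spheres of virtual complex representations \cite{CGK}. Hence $\Psi$ is flat over $R$, and every comodule is a quotient of a sum of finite iterated extensions of twists of $R$ \cite[\S 1.4]{Hov}.
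\item Let $\cE_A=\{e_V\mid V^A=0\}$. The ring $\Phi_A=\cE_A^{-1}R_A$ is the homotopy of the geometric fixed points $\Phi^AMU_A$, and is obtained from $L$ by adjoining polynomial and Laurent variables \cite{tD}.
\end{enumerate}
For a comodule $M$, the localization $\cE_A^{-1}M=\colim_{V^A=0}\cL_V\otimes M$ is again a comodule.

\subsection{Euler classes}
The first lemma is well known; see \cite{Li} for a recent use of such properties of Euler classes.

\begin{lemma}
\label{lem:Euler}
(i) We have $R_A=R/I_A$, where the invariant ideal $I_A$ is generated by a regular sequence of $\dim T/A$ Euler classes.

(ii) Let $\chi$ be a character which is non-trivial on $A$, let $B=A\cap\ker\chi$, and let $Q$ be an $MU_*MU$-comodule. The cokernel of $e_\chi$ on $R_A\otimes_LQ$ is $R_B\otimes_LQ$. The kernel is zero if $\chi|_A$ has infinite order, and is otherwise a twist of $R_B\otimes_LQ$.
\end{lemma}

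\begin{proof}
Use the Gysin sequence of $T\times_AS(\chi)\to T/A$. If $\chi|_A$ has infinite order then $S(\chi)=A/B$, and evenness shows that $e_\chi$ is injective on $R_A$ with cokernel $R_B$. Applying this successively to a basis of the characters of $T/A$ gives (i).

If $\chi|_A$ has finite order then $T\times_AS(\chi)$ has one $0$-cell and one $1$-cell, both of type $T/B$. The coboundary $R_B\to R_B$ is $R$-linear and kills $1$, so it is zero by (i). Thus the Gysin sequence is an exact sequence of comodules
$$0\lra R_B\lra R_A\stackrel{e_\chi}{\lra}R_A\lra R_B\lra0,$$
up to twists. In both cases all the terms are free over $L$, so we may tensor with $Q$.
\end{proof}

\begin{lemma}
\label{lem:descent}
The functor $Q\mapsto\Phi_A\otimes_LQ$ is an equivalence from $MU_*MU$-comodules to the comodules on which $I_A$ acts as zero and $\cE_A$ acts invertibly.
\end{lemma}

\begin{proof}
The latter are the comodules over
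$$\Phi_A\otimes_R\Psi=\pi_*(\Phi^AMU_A\wedge\Phi^AMU_A)=\Phi_A\otimes_LMU_*MU\otimes_L\Phi_A .$$
Since $\Phi_A$ is faithfully flat over $L$, the statement is faithfully flat descent.
\end{proof}

\subsection{Coherence}
\begin{defn}
A comodule is \emph{coherent} if it is finitely generated over $R$ and each of its finitely generated subcomodules is a perfect $R$-module. A complex is \emph{coherent} if it has finitely many non-zero homology comodules and they are all coherent.
\end{defn}

The two-out-of-three property of perfect modules shows that coherent comodules are closed under kernels, cokernels, extensions and twists.

\begin{prop}
\label{prop:coherent}
If $Q$ is a finitely presented $MU_*MU$-comodule then $R_A\otimes_LQ$ is coherent. In particular $R$ is a coherent comodule.
\end{prop}

\begin{proof}
The module $R_A\otimes_LQ$ is perfect by Lemma \ref{lem:Euler} (i). We may assume that the proposition holds for the proper subgroups of $A$. Then the kernel and cokernel of $e_V$ on $R_A\otimes_LQ$ are coherent whenever $V^A=0$. For a character this is Lemma \ref{lem:Euler} (ii), and in general it follows from the kernel--cokernel sequence of a composite.

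Let $N\subseteq R_A\otimes_LQ$ be a finitely generated subcomodule. By Lemma \ref{lem:descent}, $\cE_A^{-1}N=\Phi_A\otimes_LQ'$ for a finitely generated subcomodule $Q'\subseteq Q$. Both $Q'$ and $Q/Q'$ are finitely presented. The image $N''$ of $N$ in $R_A\otimes_LQ/Q'$ is finitely generated and is killed by some $e_V\in\cE_A$. It therefore lies in a coherent comodule, and is perfect.

It follows that $N'=\ker(N\to N'')$ is finitely generated. It lies in $M'=R_A\otimes_LQ'$ and contains $e_WM'$ for some $e_W\in\cE_A$. Now $M'/N'$ is the quotient of the coherent comodule $M'/e_WM'$ by a finitely generated subcomodule, so it is perfect. Hence $N'$ and $N$ are perfect.
\end{proof}

Let $\fp(A,m)$ be the kernel of $R\to\Phi_A/I_m$. It is an invariant prime ideal.

\begin{lemma}
\label{lem:prime}
The comodule $R/\fp(A,m)$ is coherent.
\end{lemma}

\begin{proof}
This comodule is the quotient of $M=R_A/I_m$ by its $\cE_A$-torsion, so it suffices to show that a single element of $\cE_A$ kills the torsion. Characters of $A$ of infinite order have Euler classes which are injective on $M$. There are only finitely many other characters, so it is enough to bound the $e_\chi$-power torsion for one character $\chi$ of $A$ of order $n>1$.

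Extend the class of $\Z\stackrel{n}{\to}\Z\to\langle\chi\rangle$ over the character group of $A$. This gives a compact abelian Lie group $\tilde A\supset A$ and an extension $\tilde\chi$ of $\chi$, of infinite order, with $A=\ker\tilde\chi^n$. Put $\tilde M=R_{\tilde A}/I_m$ and $e=e_{\tilde\chi}$. By Lemma \ref{lem:Euler}, $e$ is injective on $\tilde M$, the quotient $\tilde M/e$ is free over the domain $L/I_m$, and $M=\tilde M/e_{\tilde\chi^n}$.

Let $ux^d$ be the lowest non-zero term of the series $[n](x)$ over $L/I_m$. The quotient of $R_{S^1}$ by the $k$th power of the standard Euler class is $MU^*(\mathbb{C}P^{k-1})$. Pulling back along $\tilde\chi$, we find that $e_{\tilde\chi^n}=e^d\theta$ in $\tilde M$, with $\theta\equiv u$ modulo $e$. Suppose that $e^jz=e^d\theta y$ with $j>d$. Then $uy\equiv0$ modulo $e$, so $y$ is divisible by $e$ and we may lower $j$ by one. Thus $e^d$ kills the $e$-power torsion of $M$.
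\end{proof}

\subsection{Supports}
Let $\fq$ be a prime of $R$. If $\fq$ contains $e_\chi$ and $e_\psi$ then it contains $I_{\ker\chi\cap\ker\psi}$, by Lemma \ref{lem:Euler}. There is therefore a subgroup $B(\fq)$ such that $e_\chi\in\fq$ if and only if $\chi$ is trivial on $B(\fq)$. Thus $\fq$ contains $I_{B(\fq)}$ and is disjoint from $\cE_{B(\fq)}$.

For a complex $X$ of comodules, let $\supp X$ be the set of subgroups $A$ for which $\cE_A^{-1}X$ is not acyclic. This is a \emph{family}, that is, it is closed under passage to subgroups.

\begin{lemma}
\label{lem:generic}
Suppose that $N$ is a coherent comodule supported in a family $\cF$, and that $A$ is maximal in $\cF$. Then $\cE_A^{-1}N$ has a finite filtration with quotients of the form $\Phi_A/I_m$.
\end{lemma}

\begin{proof}
If $\fq$ is disjoint from $\cE_A$ and $N_\fq\neq0$, then $A\subseteq B(\fq)\in\cF$. So $B(\fq)=A$ and $I_A\subseteq\fq$. Hence a power of $I_A$ kills $\cE_A^{-1}N$. The comodules $I_A^jN/I_A^{j+1}N$ are coherent, and we apply Lemma \ref{lem:descent} and Landweber's theorem to their localizations.
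\end{proof}

We also need the following part of \cite[Theorem 1.3]{HM}.

\begin{thm}[Hausmann--Meier]
\label{thm:HM}
If $\fp(A,m)\subseteq\fp(B,n)$, then $B\subseteq A$ and $n\geq m+\rk\pi_0(A/B)$.
\end{thm}

\begin{cor}
\label{cor:codim}
A prime $\fq\supseteq\fp(A,m)$ contains a regular sequence of length at least
$$m+\dim T/A+\rk A-\rk B(\fq).$$
\end{cor}

\begin{proof}
Put $B=B(\fq)$. The ideal of $\Phi_B$ generated by $\fp(A,m)$ is invariant and finitely generated, and lies in the prime $\fq\Phi_B$. By Lemma \ref{lem:descent} it is $\fa\Phi_B$ for a proper finitely generated invariant ideal $\fa$ of $L$. Let $I_n$ be the radical of $\fa$. Then $I_n\subseteq\fq$ and $\fp(A,m)\subseteq\fp(B,n)$.

Since $R_B$ is free over $L$, the generators of $I_B$ followed by those of $I_n$ form a regular sequence in $\fq$. By Theorem \ref{thm:HM} its length is
$$\dim T/B+n\geq\dim T/A+m+\rk(A/B).$$
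Finally, $\rk(A/B)\geq\rk A-\rk B$.
\end{proof}

\section{Gorenstein duality}
\label{sec:Gor}
Let $D$ be the bounded derived category of comodules. We introduce two subcategories of $D$, and use duality to construct enough coherent objects of the second one.

\subsection{The rank filtration}
The letter $E$ will denote a subgroup of $T[p]$, and $\ell$ a subgroup of order $p$. Let $K_\ell$ be the complex $R\to\cE_\ell^{-1}R$, in degrees $0$ and $-1$, and put
$$\Gamma_EX=\cE_E^{-1}X\otimes_R\bigotimes_{\ell\not\subseteq E}K_\ell .$$

Every $X$ is a finite iterated extension of the complexes $\Gamma_EX$. To see this, use the triangles $K_\ell\to R\to\cE_\ell^{-1}R$ for all $\ell$. Inverting $\cE_\ell$ for a set of subgroups $\ell$ is the same as inverting $\cE_E$ for the subgroup $E$ they generate, and $\cE_E^{-1}K_\ell$ is acyclic if $\ell\subseteq E$.

\begin{defn}
For an integer $k$, we define
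\begin{align*}
D_{\geq k}&=\{X\mid H_i(\cE_E^{-1}X)=0\text{ for all $E$ and all }i<\rk E+k\},\\
D_{\leq k}&=\{X\mid H_i(\Gamma_EX)=0\text{ for all $E$ and all }i>\rk E+k\}.
\end{align*}
\end{defn}

Both classes are closed under extensions and twists.

\begin{lemma}
\label{lem:orth}
If $X\in D_{\geq1}$ and $Y\in D_{\leq0}$ then $\Hom_D(X,Y)=0$. Consequently, if $X'\to Z\to X''$ is a triangle with $X'\in D_{\geq1}$ and $X''\in D_{\leq0}$, then $Z$ determines $X'$ and $X''$ up to isomorphism.
\end{lemma}

\begin{proof}
We have $\Hom_D(X,\Gamma_EY)=\Hom_D(\cE_E^{-1}X,\Gamma_EY)$. This is zero because the source has homology only above degree $\rk E$, where the target has none. The first statement follows. It shows that $X'$ represents the functor $\Hom_D(\cdot,Z)$ on $D_{\geq1}$, which gives the second.
\end{proof}

\subsection{Dual complexes}
For a finite sequence $y$ in $R$, write $K^\bullet(y)$ for the Koszul cochain complex. We recall a standard property of grade, which needs no Noetherian hypothesis.

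\begin{lemma}
\label{lem:grade}
If every prime containing $y$ contains a regular sequence of length $g$, then $K^\bullet(y)$ has no cohomology below degree $g$.
\end{lemma}

\begin{proof}
Suppose that the lowest non-zero cohomology module $H$ is in degree $i<g$. Choose a prime $\fq$ which is minimal over the annihilator of a non-zero element $z\in H$. It contains $y$, and hence a regular sequence $w$ of length $g$. Each term of $w$ is nilpotent on $z$ in $H_\fq$, so $\Hom_R(R/(w),H)\neq0$. This module is $H^i(K^\bullet(w)\otimes K^\bullet(y))$. But $K^\bullet(w)$ is equivalent to $R/(w)$ in cohomological degree $g$, so the tensor product has no cohomology below degree $g$.
\end{proof}

Fix $A$ and $m$, and put $N=R/\fp(A,m)$ and $c=m+\dim T/A$. By Lemma \ref{lem:prime} and fact (3), $N$ has a resolution by comodules which are finite iterated extensions of twists of $R$. Dualizing this resolution defines a complex of comodules
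$$\omega(A,m)=\RHom_R(N,R)[c].$$
Its terms are coherent and $N$ is perfect, so it is a coherent complex.

\begin{prop}
\label{prop:dual}
The complex $\omega=\omega(A,m)$ has the following properties.

(i) Its support consists of subgroups of $A$.

(ii) The localization $\cE_A^{-1}\omega$ is equivalent to $\Phi_A/I_m$, in degree $0$.

(iii) The shift $\omega[\rk A]$ lies in $D_{\leq0}$.
\end{prop}

\begin{proof}
(i) The ideal $I_A$ kills the homology of $\omega$, and it meets $\cE_B$ unless $B\subseteq A$.

(ii) This is the Gorenstein condition. The module $\cE_A^{-1}N=\Phi_A/I_m$ is the quotient of $\cE_A^{-1}R$ by a regular sequence of length $c$. Hence $\cE_A^{-1}\Ext^i_R(N,R)$ is zero for $i\neq c$, and is free of rank one over $\Phi_A/I_m$ for $i=c$. By Lemma \ref{lem:descent} it comes from an $MU_*MU$-comodule which is an invertible $L/I_m$-module. Such a module is free, and its generator is primitive because it has the lowest degree.

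(iii) Put $g=c+\rk A-\rk E$. We must show that $\Gamma_E\RHom_R(N,R)$ has no cohomology below degree $g$. As a complex of modules, $\bigotimes_{\ell\not\subseteq E}K_\ell$ is a filtered colimit of complexes $K^\bullet(s)$, where $s$ consists of one element $s_\ell\in\cE_\ell$ for each $\ell\not\subseteq E$. It therefore suffices to treat $\RHom_R(N,K^\bullet(s))$.

Let $y$ be a finite sequence generating $\fp(A,m)$. Since $y$ acts as zero on $N$, the complex $\RHom_R(N,K^\bullet(s))$ is a summand of $\RHom_R(N,K^\bullet(y,s))$. Suppose that a prime $\fq$ contains $y$ and $s$. Then $B(\fq)$ contains no $\ell\not\subseteq E$, so $\rk B(\fq)\leq\rk E$. By Corollary \ref{cor:codim}, $\fq$ contains a regular sequence of length $g$. By Lemma \ref{lem:grade}, $K^\bullet(y,s)$ has no cohomology below degree $g$, and so neither does $\RHom_R(N,K^\bullet(y,s))$.
\end{proof}

\begin{example}
\label{eg:R}
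Euler classes of non-trivial characters are injective on $R$, so $\fp(T,0)=0$ and $\omega(T,0)=R$. Thus $R[r]\in D_{\leq0}$.
\end{example}

\subsection{Truncation}
We first record that maps out of a coherent complex have bounded denominators.

\begin{lemma}
\label{lem:compact}
If $X$ is coherent and $Y\in D$, then
$$\Hom_D(X,\cE_A^{-1}Y)=\colim_{V^A=0}\Hom_D(X,\cL_V\otimes Y).$$
\end{lemma}

\begin{proof}
We may suppose that $X$ and $Y$ are shifts of comodules $N$ and $M$. The cobar resolution gives a first quadrant spectral sequence from $\Ext^t_R(N,\Psi^{\otimes s}\otimes M)$ to the comodule Ext groups of $N$ and $M$. Since $N$ is perfect, these groups commute with filtered colimits in $M$.
\end{proof}

\begin{thm}
\label{thm:trunc}
Every coherent complex $X$ lies in a triangle $X'\to X\to X''$, where $X'\in D_{\geq0}$ and $X''\in D_{\leq-1}$ are coherent.
\end{thm}

\begin{proof}
Suppose that $\supp X$ lies in the family $\cF$ generated by a finite list of subgroups. We may start with the list consisting of $T$. We induct on the list, at each step replacing one member by finitely many of its proper subgroups. This process terminates, by the descending chain condition and K\"onig's lemma. If the list is empty then $X=0$.

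Let $a$ be the greatest rank of a member of $\cF$, and choose a maximal member $A$ of rank $a$. Consider the ordinary truncation
$$\tau_{\geq a}X\lra X\lra X_1 .$$
All three terms are coherent and supported in $\cF$. Since $\cE_E^{-1}X$ is acyclic when $\rk E>a$, we have $\tau_{\geq a}X\in D_{\geq0}$.

The homology of $\cE_A^{-1}X_1$ lies below degree $a$. By Lemma \ref{lem:generic}, it is filtered with finitely many quotients of the form $\Phi_A/I_m$. We remove these quotients one at a time. Let $i<a$ be the lowest degree in which this homology is non-zero, and let $\Phi_A/I_m$ be the top quotient in that degree. By Proposition \ref{prop:dual} (ii), we have a map
$$X_1\lra\cE_A^{-1}X_1\lra(\Phi_A/I_m)[i]\simeq\cE_A^{-1}\omega(A,m)[i].$$
By Lemma \ref{lem:compact} it lifts to $Y_1=\cL_V\otimes\omega(A,m)[i]$ for some $V$ with $V^A=0$. By Proposition \ref{prop:dual}, $Y_1$ is coherent, is supported in $\cF$, and lies in $D_{\leq-1}$. The fibre $X_2$ of $X_1\to Y_1$ is coherent and supported in $\cF$, and the homology of $\cE_A^{-1}X_2$ is that of $\cE_A^{-1}X_1$ with the chosen quotient removed.

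After finitely many steps we reach a complex $X_k$ for which $\cE_A^{-1}X_k$ is acyclic. Its homology is finitely generated, and so is killed by some $e_W\in\cE_A$. Each subgroup in $\supp X_k$ then lies in the kernel of a character $\chi$ occurring in $W$. We may therefore replace $A$ in the list by the subgroups $A\cap\ker\chi$. By induction there is a triangle $X_k'\to X_k\to X_k''$ of the required kind.

We have now built $X$ by successive extensions from
$$\tau_{\geq a}X,\quad X_k',\quad X_k'',\quad Y_{k-1},\quad\ldots,\quad Y_1,$$
in this order. All are coherent, the first two lie in $D_{\geq0}$, and the others lie in $D_{\leq-1}$. The octahedral axiom gives the required triangle.
\end{proof}

\section{Cousin complexes}
\label{sec:Cousin}

\begin{defn}
A comodule is \emph{pure of rank $a$} if it is a sum $\bigoplus_{\rk E=a}M_E$, where $\cE_E$ acts invertibly on $M_E$ and $\cE_\ell^{-1}M_E=0$ for every $\ell\not\subseteq E$. A \emph{Cousin complex} is a complex of comodules
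$$C_r\lra C_{r-1}\lra\cdots\lra C_0$$
in which $C_a$ is in degree $a$ and is pure of rank $a$.
\end{defn}

\begin{lemma}
\label{lem:Cousin}
Every Cousin complex lies in $D_{\geq0}\cap D_{\leq0}$. The kernel and cokernel of a chain map between Cousin complexes are Cousin complexes.
\end{lemma}

\begin{proof}
We have $\cE_E^{-1}M_{E'}=0$ unless $E\subseteq E'$. Hence $\cE_E^{-1}C_a=0$ for $a<\rk E$, and $C\in D_{\geq0}$. If $E$ is properly contained in $E'$, choose $\ell\subseteq E'$ with $\ell\not\subseteq E$; then $K_\ell\otimes M_{E'}$ is acyclic. Thus $\Gamma_EM_{E'}$ is acyclic for $E'\neq E$, whilst $\Gamma_EM_E\simeq M_E$. So $\Gamma_EC$ has homology only in degree $\rk E$.

If $E$ and $E'$ are distinct and have the same rank, there are no non-zero maps $M_{E'}\to M_E$, since the source is $\cE_E$-torsion. A map between pure comodules of the same rank therefore preserves the summands. The conditions on a summand pass to kernels and cokernels.
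\end{proof}

We can now prove the algebraic statement on which the main theorem depends.

\begin{thm}
\label{thm:abelian}
If $f:C\to C'$ is a chain map between coherent Cousin complexes, then $\ker f$ and $\coker f$ are coherent.
\end{thm}

\begin{proof}
The mapping cone of $f$ is coherent, and there is a triangle
$$(\ker f)[1]\lra\mathrm{Cone}(f)\lra\coker f .$$
By Lemma \ref{lem:Cousin}, the first term lies in $D_{\geq1}$ and the last in $D_{\leq0}$. A shift of Theorem \ref{thm:trunc} gives another such triangle, whose terms are coherent. By Lemma \ref{lem:orth} the corresponding terms are isomorphic.
\end{proof}

\section{Consequences for bordism}
\label{sec:bordism}

\subsection{The Cousin complex of a $T$-spectrum}
Let $\cF_a$ be the family of subgroups of rank at most $a$, with universal space $\bE\cF_a$. Thus $\bE\cF_{-1}$ is empty and $\bE\cF_r$ is a point. Let $W_a$ be the cofibre of $\bE\cF_{a-1\,+}\to\bE\cF_{a\,+}$. For a $T$-spectrum $F$, put
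$$C_a(F)=MU^T_{*+a}(F\wedge W_a).$$
The connecting maps $W_a\to\Sigma W_{a-1}$ make this into a complex $C(F)$. A cofibre sequence of $T$-spectra gives a long exact sequence of complexes, once the sign $(-1)^a$ is inserted in the boundary maps.

\begin{lemma}
\label{lem:top}
The complex $C(F)$ is a Cousin complex, and $C(S^0)\simeq R[r]$.
\end{lemma}

\begin{proof}
Let $S_E=\colim_{V^E=0}S^V$. Smashing with $S_E$ inverts $\cE_E$ in homology. The $A$-fixed points of $S_E$ are $S^0$ if $A\supseteq E$, and are otherwise contractible. Those of $W_a$ are $S^0$ if $\rk A=a$, and are otherwise contractible. A subgroup of rank $a$ contains exactly one $E$ of rank $a$, so there is a stable equivalence
$$W_a\simeq\bigvee_{\rk E=a}W_a\wedge S_E .$$
Also $W_a\wedge S_E\wedge S_\ell\simeq*$ if $\rk E=a$ and $\ell\not\subseteq E$. Hence $C_a(F)$ is pure of rank $a$.

Now write $C_a=C_a(S^0)$ and $N_a=MU^T_{*+a}(\bE\cF_{a\,+})$. We have $\cE_E^{-1}N_a=0$ for $\rk E>a$, and so the natural map $N_a\to C_a$ is the sum of the localizations $N_a\to\cE_E^{-1}N_a$ with $\rk E=a$. We show by descending induction that $N_a[a]\in D_{\leq0}$ and that this map is injective. The first assertion for $a=r$ is Example \ref{eg:R}.

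Suppose that $N_a[a]\in D_{\leq0}$, and let $M$ be the kernel of $N_a\to C_a$. Then $\cE_E^{-1}M=0$ whenever $\rk E\geq a$, so $M[a]\in D_{\geq1}$. By Lemma \ref{lem:orth} the inclusion of $M$ in $N_a$ is zero, and so $M=0$. The homology exact sequence therefore becomes
$$0\lra N_a\lra C_a\lra N_{a-1}\lra0 .$$
This exhibits $N_{a-1}[a-1]$ as an extension of $N_a[a]$ by $C_a[a-1]$, both of which lie in $D_{\leq0}$. This completes the induction. Splicing the short exact sequences shows that $C(S^0)$ is a resolution of $N_r=R$.
\end{proof}

\begin{prop}
\label{prop:finite}
If $F$ is a finite $T$-CW spectrum then $C(F)$ is coherent.
\end{prop}

\begin{proof}
The class of $F$ for which $C(F)$ is coherent is closed under suspension and desuspension. It is closed under cofibres by Theorem \ref{thm:abelian} and the long exact sequence. It contains $S^V$ for every complex representation $V$, since $C(S^V)=\cL_V\otimes C(S^0)$.

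If $\chi_1,\ldots,\chi_k$ is a basis for the characters of $T/A$, then $T/A_+$ is the smash product of the spectra $S(\chi_i)_+$. Each of these is the fibre of $S^0\to S^{\chi_i}$. So $T/A_+$ is finitely built from complex representation spheres, and the class contains all the cells.
\end{proof}

\subsection{Borel homology}
Let $\chi_1,\ldots,\chi_r$ be a basis for the characters of $T$, put $x_i=e_{\chi_i}$, and form the stable Koszul complex
$$K_\infty=\bigotimes_{i=1}^r\bigl(R\lra R[1/x_i]\bigr).$$

\begin{lemma}
\label{lem:Borel}
The complex $K_\infty\otimes_RC(F)$ has homology only in degree $0$, where it is $MU^T_*(ET_+\wedge F)$.
\end{lemma}

\begin{proof}
If $E\neq1$ then some $x_i$ lies in $\cE_E$. Hence $K_\infty\otimes C_a(F)$ is acyclic for $a\geq1$, and we need only consider $C_0(F)=MU^T_*(\bE\cF_{0\,+}\wedge F)$.

The members of $\cF_0$ are finite of order prime to $p$. For each $i$, every element of $C_0(F)$ is therefore killed by a product of Euler classes of characters $\chi_i^n$ with $n$ prime to $p$. Such an Euler class is $x_i\theta$ with $\theta\equiv n$ modulo $x_i$, so $x_i$ and $\theta$ generate the unit ideal. It follows that $M\to M[1/x_i]$ is surjective for every submodule $M\subseteq C_0(F)$. Applying this for $i=1,\ldots,r$ in turn, we see that $K_\infty\otimes C_0(F)$ is equivalent to the submodule of elements killed by a power of each $x_i$.

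On the topological side, $ET_+$ is the smash product of the spectra $S(\infty\chi_i)_+$, and $S(\infty\chi_i)_+$ is the fibre of the map $S^0\to S^{\infty\chi_i}$ which inverts $x_i$. The same surjectivity identifies this submodule with the homology of $ET_+\wedge\bE\cF_{0\,+}\wedge F\simeq ET_+\wedge F$.
\end{proof}

We now drop the convention that everything is localized at $p$.

\begin{thm}
\label{thm:main}
If $G$ is a compact Lie group and $X$ is a finite $G$-CW complex, then $MU_*(EG\times_GX)$ has finite projective dimension over $MU_*$.
\end{thm}

\begin{proof}
Embed $G$ in a unitary group $U$ with maximal torus $T$, and put $Y=U\times_GX$ and $Z=EU\times_TY$. Then $Z\to EU\times_UY\simeq EG\times_GX$ is a flag bundle. By the projective bundle theorem, $MU_*(Z)$ is a sum of shifts of $MU_*(EG\times_GX)$, so it suffices to consider $Z$. The orbits in $Y$ are compact smooth $T$-manifolds, so $Y$ has the homotopy type of a finite $T$-CW complex \cite{Ill}.

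First localize at a prime $p$. By the Adams isomorphism and Lemma \ref{lem:Borel},
$$MU_{*-r}(Z)_{(p)}\cong MU^T_*(ET_+\wedge Y_+)\simeq K_\infty\otimes_RC(Y_+).$$
By Proposition \ref{prop:finite}, $C(Y_+)$ has perfect homology modules, so it is equivalent to a bounded complex of projective $R$-modules. The terms of $K_\infty$ are flat over $R$, and $R$ is free over $L$. Thus $MU_*(Z)_{(p)}$ is equivalent to a bounded complex of flat $L$-modules, and so has finite flat dimension.

Next, $H^*(Z;\Z)$ is finitely generated over the Noetherian ring $H^*(BT;\Z)$, so it has $p$-torsion for only finitely many $p$. At the other primes the Atiyah--Hirzebruch spectral sequence collapses and $MU_*(Z)_{(p)}$ is free. Hence $MU_*(Z)$ has finite flat dimension $d$ over $MU_*$.

Finally, $MU_*(Z)$ is bounded below and is finitely generated over $\Z$ in each degree. Choose a resolution by free modules with the same two properties. The $d$th syzygy $M$ is flat, so $M\otimes_{MU_*}\Z$ is free over $\Z$ and $\mathrm{Tor}_1^{MU_*}(M,\Z)=0$. By the graded Nakayama lemma, $M$ is free.
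\end{proof}

\begin{cor}
For each prime $p$ and all sufficiently large $n$, there is an isomorphism
$$\BPn_*\otimes_{BP_*}BP_*(EG\times_GX)\cong\BPn_*(EG\times_GX),$$
and $v_n$ acts injectively on this module.
\end{cor}

\begin{proof}
The $BP$-homology has the same projective dimension as the $p$-local $MU$-homology. For a connective spectrum, dimension at most $n+1$ is equivalent both to the displayed isomorphism and to the injectivity of $v_{n+1}$ on $BP\langle n+1\rangle$-homology. This is proved in \cite{JW73} for finite complexes and is extended in \cite{Yos}.
\end{proof}

\section{Examples and variations}

\subsection{Examples}
In the simplest case the Cousin complex is familiar.

\begin{example}
Take $G=\Z/p$ inside the circle $T$, and $F=T/G_+$. Localized at $p$, the complex $C(F)$ is the boundary map
$$\Phi_G\lra MU_{*-1}(BG)$$
in tom Dieck's exact sequence \cite{tD}. Neither term is finitely generated over $R$. However, the kernel is $R/\fp(G,0)$ and the cokernel is $L$, and both are coherent.
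\end{example}

\begin{example}
Suppose that a discrete group $\Pi$ has a cocompact classifying space $\underline{E}\Pi$ for proper actions, and a torsion-free normal subgroup $\Pi_0$ of finite index. Then $X=\underline{E}\Pi/\Pi_0$ is a finite complex for the group $G=\Pi/\Pi_0$, and $EG\times_GX\simeq B\Pi$. So $MU_*(B\Pi)$ has finite projective dimension. This applies to arithmetic groups, mapping class groups and finitely generated Coxeter groups.
\end{example}

\subsection{Variations}
The proof gives more than the finiteness of the dimension. Localize at $p$ again, let $F$ be a finite $T$-CW spectrum, and put $H=MU^T_*(ET_+\wedge F)$. By Lemma \ref{lem:Borel},
$$K^\bullet(x_1,\ldots,x_r)\otimes_RH\simeq K^\bullet(x_1,\ldots,x_r)\otimes_RC(F).$$
The right hand side is a perfect complex over $R/(x_1,\ldots,x_r)=L$. Hence every module $\Ext^i_R(L,H)$ is finitely presented over $L$, so that $H$ is \emph{cofinite} in the sense of Hartshorne \cite{Har}. For instance, the classes in $H$ killed by all the $x_i$ form a finitely presented $L$-module.

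Hartshorne showed that local cohomology modules need not be cofinite, even over Noetherian rings. His example is the hypersurface $ux+vy=0$, on which the locus $x=y=0$ has codimension one although two equations are needed to define it. Corollary \ref{cor:codim} rules out this behaviour for invariant primes. This is why we have worked with comodules throughout.

The induction in Theorem \ref{thm:trunc} depends on the lengths of Landweber filtrations, which we have not estimated. We therefore obtain no explicit bound for the projective dimension in terms of $G$.

\end{document}
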